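\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newenvironment{restate}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\FP}{\mathsf{FP}}
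\newcommand{\Sig}{\Sigma_{\leqslant}}

\title{Orders, foliations, and \texorpdfstring{$\ell^2$}{l2}-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the non-negative cone of a non-trivial left-invariant total preorder on a group is of type $\FP_n(\QQ)$, then the group is $\ell^2$-acyclic and of determinant class up to degree $n$. For preorders given by characters, the acyclicity is the theorem of Hughes--Kielak on BNSR invariants. We deduce that groups with non-zero first $\ell^2$-Betti number have no coarsely connected positive cones, and we extend the method to prove that closed manifolds with a real analytic codimension-one foliation are $\ell^2$-acyclic. We also show that the analogous statement for quasimorphisms is false.
\end{abstract}

\maketitle

\section{Introduction}

L\"uck's mapping torus theorem \cite{Lueck1994} says that the mapping torus of a self-equivalence of a finite complex is $\ell^2$-acyclic. The invariants of Bieri, Neumann, Renz, and Strebel \cite{BNS,BR} record a one-sided weakening of fibring: a non-zero character $\varphi\colon G\to\RR$ lies in $\Sigma^n(G;\QQ)$ when the monoid $G_\varphi=\{g:\varphi(g)\geq0\}$ is of type $\FP_n(\QQ)$. Hughes and Kielak \cite{HK} proved that this weakening is enough to force vanishing.

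\begin{thm}[Hughes--Kielak]\label{thm HK}
For a group $G$ of type $\FP_n(\QQ)$, the invariant $\Sigma^n(G;\QQ)$ is empty unless $b_n^{(2)}(G)=0$.
\end{thm}

The statement has no content for groups without characters, and its proof is tied to them: one perturbs $\varphi$ to a map onto $\ZZ$ and works with Laurent series over the kernel. We show that the character can be dispensed with.

By a \emph{cone} in $G$ we mean a submonoid $P\neq G$ with $P\cup P^{-1}=G$. The monoids $G_\varphi$ are cones. So is the set of non-negative elements of any left order on a non-trivial group, and so is $\{g:g(x)\geq x\}$ for any orientation-preserving action on the line and any point $x$ that is not globally fixed. We write $\Sig^n(G;\QQ)$ for the set of cones of type $\FP_n(\QQ)$.

\begin{thmx}\label{thm groups}
Suppose that $G$ is a countable group of type $\FP_n(\QQ)$ with $\Sig^n(G;\QQ)\neq\emptyset$. Then $b_i^{(2)}(G)=0$ for all $i\leq n$, and $G$ is of determinant class up to degree $n$.
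\end{thmx}

Taking $P=G_\varphi$ recovers Theorem~\ref{thm HK}, which we do not use. Our hypothesis is strictly weaker: there are groups with $\Sig^n(G;\QQ)\neq\emptyset$ for all $n$ in which no finite-index subgroup has a non-zero character (Example~\ref{ex lifts}). The assertion about determinant class, the condition needed to define $\ell^2$-torsion, appears to be new even for characters. That condition is usually obtained from the Determinant Conjecture, which holds for sofic groups \cite{ES} but to which a counterexample has been announced \cite{OAI}. A different extension of $\Sigma^1$ by means of orders, namely partial orders on nilpotent groups, was introduced by Klinge \cite{Klinge}.

The version for spaces strengthens \cite[Theorem~B]{HK} in the same two ways. The invariant $\Sig^n(X;\QQ)$ is defined in Section~\ref{sec cones}.

\begin{thmx}\label{thm spaces}
Suppose that $X$ is a connected CW complex with finite $n$-skeleton and countable fundamental group, and that $\Sig^n(X;\QQ)\neq\emptyset$. Then $b_i^{(2)}(\widetilde X;\pi_1X)=0$ for all $i\leq n$, and $\widetilde X$ is of determinant class up to degree $n$.
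\end{thmx}

In degree one, Theorem~\ref{thm groups} bears on the geometry of left orders. Hermiller and \v Suni\'c \cite{HS} proved that no positive cone in a free product is described by a regular language. Alonso, Antol\'in, Brum, and Rivas \cite{AABR} used actions on trees and on the hyperbolic plane to show that positive cones are never coarsely connected in several classes of groups, including free products, hyperbolic surface groups, and non-abelian limit groups. These three classes are covered by a single criterion, which requires no splitting.

\begin{corx}\label{cor cones}
If $G$ is finitely generated and $b_1^{(2)}(G)\neq0$, then no cone in $G$ is coarsely connected. In particular, no left order on $G$ has a finitely generated or regular positive cone.
\end{corx}

On a manifold, the geometric counterpart of a character is a closed $1$-form, and Farber \cite{Farber} bounded $\ell^2$-Betti numbers by the numbers of zeros of such a form. A closed $1$-form without zeros defines a codimension-one foliation in which no closed transversal is null-homotopic. We prove that this property of the foliation suffices by itself.

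\begin{thmx}\label{thm foliations}
Let $M$ be a closed connected smooth manifold with a codimension-one $C^1$ foliation. If no closed transversal is null-homotopic, then $b_i^{(2)}(\widetilde M;\pi_1M)=0$ for all $i$, and $\widetilde M$ is of determinant class.
\end{thmx}

Thurston \cite{Thurston} showed that a closed connected manifold has a smooth codimension-one foliation as soon as $\chi(M)=0$. In the real analytic category, Haefliger \cite{Haefliger} found a further obstruction: $\pi_1M$ must be infinite, that is, $b_0^{(2)}$ must vanish. The same obstruction exists in every degree.

\begin{corx}\label{cor analytic}
If a closed connected manifold $M$ carries a real analytic codimension-one foliation, then $b_i^{(2)}(\widetilde M;\pi_1M)=0$ for all $i$.
\end{corx}

Another natural substitute for characters is provided by homogeneous quasimorphisms. The resulting quasi-BNS invariant is due to Heuer and Kielak \cite{HeuerKielak}; see \cite{HeimThomas} for higher degrees. In that setting the vanishing theorem fails, already in degree one.

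\begin{thmx}\label{thm quasi}
There is a hyperbolic group $G$ with $b_1^{(2)}(G)\neq0$ and a non-zero homogeneous quasimorphism $\varphi\colon G\to\RR$ for which both $\{g:\varphi(g)\geq0\}$ and $\{g:\varphi(g)\leq0\}$ are coarsely connected.
\end{thmx}

\subsection*{The idea behind the proofs}

Suppose that a chain map $f$ is homotopic to the identity and sends each cell to a combination of strictly higher cells. Then $1-f$ is null-homotopic, so to kill $\ell^2$-homology it is enough to know that $1-f$ is injective on $\ell^2$-chains. The series $\sum f^k$ need not converge, and we make no attempt to sum it. If `higher' refers to an invariant total order, then injectivity follows by orthogonalising along the order. This idea goes back to Helson--Lowdenslager \cite{HL}, and the conclusion is a matrix form of a theorem of Linnell \cite{Linnell}. The order may even be random, provided that its law is invariant. In that generality the tool is Austin's version of Szeg\H o's formula \cite{Austin}, which also bounds the determinant.

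It remains to find $f$ and the order. A cone comes with an order, and we construct $f$ by homological algebra over the cone. A foliation comes with $f$, namely a transverse flow, but the leaves in the universal cover are only partially ordered. Invariant partial orders do not in general extend to invariant random total orders \cite{GLM}. We show that this one does, by mapping the leaf space to a tree and randomising a construction of Dicks--\v Suni\'c \cite{DS}.

\subsection*{Outline of the paper}

Section~\ref{sec prelims} collects definitions and the results that we quote. In Section~\ref{sec triangular} we prove the vanishing criterion, Proposition~\ref{prop criterion}. Sections~\ref{sec pushing} and~\ref{sec leaves} supply its input for cones and for foliations, respectively. Results \ref{thm groups}--\ref{cor analytic} are deduced in Section~\ref{sec proofs}, and Theorem~\ref{thm quasi} is proved in Section~\ref{sec quasi}. Section~\ref{sec ex} contains examples.

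\section{Preliminaries}\label{sec prelims}

Groups are countable, modules are left modules, and chain complexes vanish in negative degrees.

\subsection{\texorpdfstring{$\ell^2$}{l2}-Betti numbers and determinants}\label{sec l2}

Our reference is \cite{Lueck2002}. For a complex $C$ of free $\QQ G$-modules we put
\[b_i^{(2)}(C)=\dim_{\caln G}H_i(\caln G\otimes_{\QQ G}C),\]
where $\caln G$ is the group von Neumann algebra. The dimension is additive on short exact sequences of $\caln G$-modules.

A finitely generated free $\QQ G$-module has the form $\QQ B$, where $B$ is a free $G$-set with a finite set $B_0$ of orbit representatives. Maps between such modules extend to bounded $G$-operators between the spaces $\ell^2B$, and we keep the same names for the extensions. The trace of a bounded $G$-operator $A$ on $\ell^2B$ is $\tr A=\sum_{b\in B_0}\langle Ab,b\rangle$. A \emph{Hilbert module} will mean a closed $G$-invariant subspace of such an $\ell^2B$. A bounded $G$-operator between Hilbert modules is a \emph{weak isomorphism} if it is injective and has dense image. Weak isomorphisms preserve dimension, and between modules of equal dimension either of the two conditions implies the other.

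For a bounded $G$-operator $x$ between Hilbert modules, let $\nu_x$ be the spectral measure of $x^*x$ with respect to the trace. Then $x$ is injective if and only if $\nu_x(\{0\})=0$. The \emph{Fuglede--Kadison determinant} is
\[\det x=\exp\Big(\frac12\int_{(0,\infty)}\log\lambda\,d\nu_x(\lambda)\Big)\in[0,\infty).\]
By \cite[Theorem~3.14]{Lueck2002}, for weak isomorphisms $x$ and $y$ we have
\begin{equation}\label{eqn det}
\det(xy)=\det x\cdot\det y\qquad\text{and}\qquad\det\begin{pmatrix}x&z\\0&y\end{pmatrix}=\det x\cdot\det y
\end{equation}
whenever the left-hand sides make sense. Restriction to a subgroup of index $k<\infty$ multiplies dimensions by $k$ and raises determinants to the power $k$.

\begin{defn}[Determinant class]
A complex of free $\QQ G$-modules, finitely generated in degrees at most $n$, is \emph{of determinant class up to degree $n$} if $\det\partial_i>0$ for all $i\leq n$. We apply this to spaces through their cellular chains, and to groups through free resolutions of $\QQ$. We omit the degree if the condition holds for all $n$.
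\end{defn}

\begin{lemma}\label{lem homotopy}
Among free complexes finitely generated in degrees at most $n$, being of determinant class up to degree $n$ is a chain homotopy invariant.
\end{lemma}
\begin{proof}
Writing $C_i=\QQ B_i$, associate to $C$ the finite complex of Hilbert modules
\[\ell^2B_n/\ker\partial_n\to\ell^2B_{n-1}\to\dots\to\ell^2B_0.\]
Homotopy equivalences descend to these complexes, since a map of the form $\partial_{n+1}h\colon C_n\to C_n$ extends to an operator with image in $\ker\partial_n$. By the theorem of Gromov--Shubin \cite[Theorem~2.19]{Lueck2002}, the functions $\lambda\mapsto\nu_{\partial_i}((0,\lambda])$ of homotopy equivalent finite Hilbert complexes bound one another near $0$ after rescaling $\lambda$. Finally, $\det\partial_i>0$ if and only if $\int_0^1\nu_{\partial_i}((0,\lambda])\lambda^{-1}d\lambda<\infty$.
\end{proof}

\subsection{Cones and their BNSR invariants}\label{sec cones}

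Let $P$ be a cone in $G$. Put $H=P\cap P^{-1}$ and $P_+=P\smallsetminus P^{-1}$. Then $H$ is a subgroup, $P_+$ is non-empty, and $PP_+=P_+P=P_+$. The rule
\[gH<g'H\iff g^{-1}g'\in P_+\]
defines a $G$-invariant total order on $G/H$. Any two translates $gP$ and $g'P$ are nested.

A monoid $P$ is of \emph{type $\FP_n(\QQ)$} if the trivial $\QQ P$-module $\QQ$ has a projective resolution that is finitely generated in degrees at most $n$. A chain map is an \emph{$n$-equivalence} if it is bijective on $H_i$ for $i<n$ and surjective on $H_n$.

\begin{defn}[BNSR invariants of cones]
For a complex $C$ of $\QQ G$-modules, let $\Sig^n(C;\QQ)$ be the set of cones $P$ for which there is a $\QQ P$-linear $n$-equivalence $F\to C$, with $F$ a complex of finitely generated projective $\QQ P$-modules. For a connected CW complex $X$ with $\pi_1X=G$, put $\Sig^n(X;\QQ)=\Sig^n(C_\bullet(\widetilde X;\QQ);\QQ)$.
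\end{defn}

For $P=G_\varphi$ this is the definition of Farber--Geoghegan--Sch\"utz \cite{FGS}. Working with right modules instead would replace $P$ by the cone $P^{-1}$, and so would not affect our statements.

\subsection{Invariant random orders}

An \emph{invariant random order} on a countable $G$-set $Y$ is a $G$-invariant Borel probability measure on the compact space of total orders on $Y$. We write $\EE$ for expectation.

\begin{defn}[Triangular endomorphism]
Let $B$ be a free $G$-set with finitely many orbits. A $\QQ G$-endomorphism $f$ of $\QQ B$ is \emph{triangular} if there is an invariant random order on $B$ such that, almost surely, $b<c$ whenever $c$ lies in the support of $f(b)$.
\end{defn}

\begin{remark}\label{rem ties}
To prove that $f$ is triangular, it suffices to find a $G$-map $v\colon B\to Y$ and an invariant random order on $Y$ such that, almost surely, $v(b)<v(c)$ for all such $b$ and $c$. Indeed, give the elements of $B$ independent uniform labels in $[0,1]$, order $B$ by $v$, and use the labels to break ties.
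\end{remark}

\subsection{Foliations}

Foliations are of codimension one and of class $C^1$; see \cite{CC} for background. A \emph{chart} is a foliation chart of the form $(0,1)^{m-1}\times(0,1)$, and its \emph{plaques} are the level sets of the last coordinate. A \emph{transversal} is a $C^1$ path transverse to the leaves, and a \emph{closed transversal} is such a map from the circle; neither need be injective. For a co-oriented foliation, a transversal is \emph{positive} if it follows the co-orientation, and we take the last coordinate of each chart to increase in the positive direction.

\begin{thm}[Haefliger {\cite{Haefliger}}]\label{thm Haefliger}
A real analytic codimension-one foliation has no null-homotopic closed transversal.
\end{thm}

The next lemma is classical.

\begin{lemma}\label{lem leaves}
Consider a co-oriented foliation without closed transversals on a simply connected manifold, and let $\lambda$ be a leaf.
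\begin{enumerate}
\item\label{leaves 1} The leaf $\lambda$ contains at most one plaque of each chart.
\item\label{leaves 2} Its complement has two components $\lambda^-$ and $\lambda^+$, and a positive transversal can meet $\lambda$ only by crossing from $\lambda^-$ to $\lambda^+$.
\item\label{leaves 3} If $\kappa$ is another leaf, with $\kappa\subset\lambda^\epsilon$ and $\lambda\subset\kappa^\delta$, then $\lambda\cup\lambda^{-\epsilon}\subset\kappa^\delta$. In particular, $\lambda^{-\epsilon}\cap\kappa^{-\delta}=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two plaques of one chart are joined by a positive transversal. If both lie in $\lambda$, we close this transversal up by a path in $\lambda$, and tilt that path along a chain of charts to obtain a closed transversal. This proves \eqref{leaves 1}. Hence $\lambda$ is a properly embedded, connected, two-sided hypersurface. Every loop has intersection number zero with it, which gives \eqref{leaves 2}. For \eqref{leaves 3}, the set $\lambda\cup\lambda^{-\epsilon}$ is connected, misses $\kappa$, and meets $\kappa^\delta$.
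\end{proof}

\section{Passing from random orders to \texorpdfstring{$\ell^2$}{l2}-homology}\label{sec triangular}

In this section we show that a triangular map homotopic to the identity forces $\ell^2$-homology to vanish. Fix a free $G$-set $B$, a finite set $B_0$ of orbit representatives, and an invariant random order $\omega$ on $B$.

\begin{lemma}\label{lem transport}
Suppose that for each order $\omega$ we are given an orthonormal family $(w_b^\omega)_{b\in B}$ in $\ell^2B$, depending measurably on $\omega$, with $w_{gb}^{g\omega}=gw_b^\omega$. Then every bounded $G$-operator $S$ on $\ell^2B$ satisfies
\[\sum_{b\in B_0}\EE\|Sw_b\|^2=\tr(SS^*).\]
\end{lemma}
\begin{proof}
The function $m(a,b)=\EE|\langle Sw_b,a\rangle|^2$ satisfies $m(ga,gb)=m(a,b)$. Therefore $\sum_{b\in B_0}\sum_{a\in B}m(a,b)=\sum_{a\in B_0}\sum_{b\in B}m(a,b)$, that is,
\begin{equation}\label{eqn transport}
\sum_{b\in B_0}\EE\|Sw_b\|^2=\sum_{a\in B_0}\EE\sum_{b\in B}|\langle w_b,S^*a\rangle|^2.
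\end{equation}
For $S=1$ the left-hand side is $|B_0|$, while each inner sum on the right is at most $1$ by Bessel's inequality. So, almost surely, every $a\in B_0$ lies in the closed span of the vectors $w_b$. By invariance and countability the same holds for every $a\in B$. Thus $(w_b)_b$ is almost surely an orthonormal basis, and for general $S$ the right-hand side of \eqref{eqn transport} equals $\sum_{a\in B_0}\|S^*a\|^2=\tr(SS^*)$.
\end{proof}

Formula \eqref{eqn Szego} below is a variant of \cite[Theorem~B]{Austin}, which is derived there from the work of Arveson and Labuschagne on subdiagonal algebras. We need it only for invertible operators, where a direct argument is available.

\begin{prop}\label{prop injective}
If $f\colon\QQ B\to\QQ B$ is triangular, then $x=1-f$ is injective on $\ell^2B$ and $\det x\geq1$.
\end{prop}
\begin{proof}
Take $\omega$ to be a random order witnessing that $f$ is triangular. For $s>0$ put $A_s=x^*x+s$. For $b\in B$ let $V_b$ be the closed span of $\{c\in B:c>b\}$, and let $\pi_b$ be the orthogonal projection onto $V_b$. Define
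\[\xi_b(s)=b-(\pi_bx^*x\pi_b+s)^{-1}\pi_bx^*xb,\qquad d_b(s)=\langle A_s\xi_b(s),\xi_b(s)\rangle.\]
These depend smoothly on $s$, and continuously and equivariantly on $\omega$, since $\omega\mapsto\pi_b$ is strongly continuous. We have
\[\xi_b\in b+V_b\qquad\text{and}\qquad A_s\xi_b\perp V_b.\]
Hence $d_b(s)$ is the minimum of $\langle A_s\xi,\xi\rangle$ over $\xi\in b+V_b$, and in particular $s\leq d_b(s)\leq s+\|x\|^2$.

\begin{claim}
For every $s>0$ we have
\begin{equation}\label{eqn Szego}
\tr\log A_s=\sum_{b\in B_0}\EE\log d_b(s).
\end{equation}
\end{claim}
\begin{proof}[Proof of the claim]
If $c>b$ then $\xi_c\in V_b$, and so $\langle A_s\xi_b,\xi_c\rangle=0$. As the order is total, the vectors $w_b=d_b^{-1/2}A_s^{1/2}\xi_b$ are orthonormal. The derivative of $\xi_b$ in $s$ lies in $V_b$, so it is orthogonal to $A_s\xi_b$. It follows that $d_b'=\|\xi_b\|^2$, and therefore $(\log d_b)'=\|A_s^{-1/2}w_b\|^2$. Lemma~\ref{lem transport} gives
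\[\sum_{b\in B_0}\EE(\log d_b)'=\tr(A_s^{-1})=(\tr\log A_s)'.\]
Integrating, and using Tonelli's theorem, we see that the two sides of \eqref{eqn Szego} differ by a constant. Both lie between $|B_0|\log s$ and $|B_0|\log(s+\|x\|^2)$, so letting $s\to\infty$ shows that the constant is zero.
\end{proof}

Almost surely, $xb\in b+V_b$ and $xV_b\subseteq V_b$. Thus $x\xi_b\in b+V_b$, and $d_b(s)\geq\|x\xi_b\|^2\geq1$. By the claim,
\[\int_{[0,\infty)}\log(\lambda+s)\,d\nu_x(\lambda)\geq0\]
for all $s>0$. Monotone convergence as $s\to0$ yields both $\nu_x(\{0\})=0$ and $\det x\geq1$.
\end{proof}

The resulting criterion applies one degree at a time.

\begin{prop}\label{prop criterion}
Let $C$ be a complex of free $\QQ G$-modules with $C_i=\QQ B$ finitely generated. Suppose that there are $\QQ G$-maps $h_{i-1}\colon C_{i-1}\to C_i$ and $h_i\colon C_i\to C_{i+1}$ and a triangular endomorphism $f$ of $C_i$ with
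\[\partial_{i+1}h_i+h_{i-1}\partial_i=1-f.\]
Then $b_i^{(2)}(C)=0$. If $C_{i-1}$ is also finitely generated, then $\det\partial_i>0$.
\end{prop}
\begin{proof}
Put $x=1-f$. By Proposition~\ref{prop injective}, $x$ is injective on $\caln G\otimes_{\QQ G}C_i\subseteq\ell^2B$. It sends the cycles in this module into the boundaries. Hence cycles and boundaries have the same finite dimension, and $b_i^{(2)}(C)=0$.

For the second assertion, let $Z$ be the kernel of $\partial_i$ on $\ell^2B$, and let $\pi$ be the projection onto $Z^\perp$. Since $xZ\subseteq Z$, the operator $x$ is block upper triangular on $Z\oplus Z^\perp$, with diagonal blocks
\[x_1=x|_Z\qquad\text{and}\qquad x_2=\pi h_{i-1}\partial_i|_{Z^\perp}.\]
As $x$ is a weak isomorphism, $x_1$ is injective and $x_2$ has dense image, so both are weak isomorphisms. By \eqref{eqn det} we have $\det x_1\cdot\det x_2=\det x\geq1$, and so $\det x_2>0$.

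Let $W=\overline{\im\partial_i}$. Then $x_2$ is the composite of the weak isomorphism $\partial_i\colon Z^\perp\to W$ with $y=\pi h_{i-1}|_W$. The operator $y$ has dense image and its domain and codomain have equal dimension, so it is a weak isomorphism too. Thus $\det y\cdot\det\partial_i=\det x_2>0$.
\end{proof}

\section{Pushing chains into a cone}\label{sec pushing}

Bieri and Renz \cite{BR} characterised $\Sigma^n$ by the existence of chain maps that increase the value of a character. We need such maps for cones. Right translation need not respect the order even coarsely, so we do not work on the given complex, but on one induced from the cone.

\begin{prop}\label{prop pushing}
Let $C$ be a complex of free $\QQ G$-modules with $\Sig^n(C;\QQ)\neq\emptyset$. Then $C$ is chain homotopy equivalent to a free complex $D$, finitely generated in degrees at most $n$, whose identity is chain homotopic to a map that is triangular in each degree at most $n$.
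\end{prop}
\begin{proof}
Let $P\in\Sig^n(C;\QQ)$, and let $\alpha\colon F\to C$ be an $n$-equivalence as in the definition. We first improve $F$. Discard the modules of degree greater than $n$. For $i=0,\dots,n-1$ in turn, make $F_i$ free by adding a complex $Q\xrightarrow{1}Q$ in degrees $i+1$ and $i$, with $Q$ finitely generated projective. Then make $F_n$ free by adding such a module with zero differential. Extended by zero, $\alpha$ remains an $n$-equivalence, so its mapping cone has no homology in degrees at most $n$. We kill the remaining homology by attaching free generators to $F$ in degrees greater than $n$. Now $F$ is free over $\QQ P$, it is finitely generated in degrees at most $n$, and $\alpha$ is a quasi-isomorphism.

Put $D=\QQ G\otimes_{\QQ P}F$, which contains $F$, and let $\beta\colon D\to C$ be the $\QQ G$-linear extension of $\alpha$.

\begin{claim}
For every non-empty $S\subseteq G$, the map $\beta$ restricts to a quasi-isomorphism of complexes of vector spaces $\bigcup_{g\in S}gF\to C$.
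\end{claim}
\begin{proof}[Proof of the claim]
The restriction of $\beta$ to $gF$ is $g\circ\alpha\circ g^{-1}$. This is a quasi-isomorphism, because $g$ acts invertibly on $C$. Any two translates of $P$ are nested, and hence so are any two of the subcomplexes $gF$. Homology commutes with directed unions.
\end{proof}

Taking $S=G$ shows that $\beta$ is a quasi-isomorphism of free $\QQ G$-complexes, and so a homotopy equivalence. Next take $S=P_+$, and put $F_+=\bigcup_{g\in P_+}gF$. If $E_i$ is a basis of $F_i$, then $(F_+)_i=\bigoplus_{e\in E_i}\QQ P_+e$, so $F_+$ is a $\QQ P$-subcomplex of $F$. The claim implies that the inclusion $F_+\to F$ is a quasi-isomorphism. Since $F$ is free, its identity lifts through this inclusion up to homotopy \cite[Section~I.8]{Brown}. We obtain a $\QQ P$-chain map $f\colon F\to F$, homotopic to the identity, with image in $F_+$.

Extend $f$ and the homotopy to $D$. For $i\leq n$ we have $D_i=\QQ B$ with $B=\{ge:g\in G,\ e\in E_i\}$. The support of $f(ge)$ consists of elements $gpe'$ with $p\in P_+$ and $e'\in E_i$, and $gH<gpH$ in the invariant order on $G/H$. So $f$ is triangular on $D_i$, by Remark~\ref{rem ties} applied to $v(ge)=gH$.
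\end{proof}

\section{Random orders on leaf spaces}\label{sec leaves}

\subsection{Oriented trees}

Let $T$ be an $\RR$-tree with a partial order. A non-degenerate arc $[x,y]$ is \emph{ascending} if it is strictly increasing when traversed from $x$ to $y$, and \emph{monotone} if $[x,y]$ or $[y,x]$ is ascending. A strictly increasing path is injective, so a concatenation of ascending arcs is an ascending arc.

\begin{defn}[Oriented tree]
We call $T$ an \emph{oriented tree} if every non-degenerate arc is a concatenation of finitely many monotone arcs. Actions on oriented trees are by order-preserving homeomorphisms, and need not be isometric.
\end{defn}

Dicks and \v Suni\'c \cite{DS} order the vertices of an oriented simplicial tree by counting edges and turns with signs, given an order on each link. We adapt their count to $\RR$-trees, and choose the orders on the links at random.

\begin{prop}\label{prop tree order}
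Let $G$ act on an oriented tree $T$, and let $Y\subseteq T$ be countable and $G$-invariant. There is an invariant random order on $Y$ in which $x<y$ whenever $[x,y]$ is ascending.
\end{prop}
\begin{proof}
A \emph{direction} at $v\in T$ is a component of $T\smallsetminus\{v\}$; let $\alpha_{vx}$ be the one containing $x$. Put $s(\alpha_{vx})=1$ if short initial segments of $[v,x]$ are ascending, and $s(\alpha_{vx})=-1$ otherwise. This is well defined, as two arcs leaving $v$ in the same direction share an initial segment. An interior point $v$ of $[x,y]$ is a \emph{turn} if $s(\alpha_{vx})=s(\alpha_{vy})$. The turns are the points at which the arc switches between ascending and descending, and every arc has finitely many of them.

Let $V$ consist of all turns of arcs with endpoints in $Y$, together with all medians of triples in $Y$. The directions $\alpha_{vx}$ with $v\in V$ and $x\in Y\smallsetminus\{v\}$ form a countable $G$-set. Give them independent uniform labels $u_\alpha\in[0,1]$, and discard the null event that two labels coincide. For distinct directions $\alpha,\beta$ at the same point, put
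\[c(\alpha,\beta)=\begin{cases}0&\text{if }s(\alpha)\neq s(\beta),\\ \sgn(u_\beta-u_\alpha)&\text{if }s(\alpha)=s(\beta)\text{ and both are labelled.}\end{cases}\]
For every non-degenerate subarc $[x,y]$ of an arc with endpoints in $Y$, define
\[\tau(x,y)=\frac{s(\alpha_{xy})-s(\alpha_{yx})}2+\sum_{v\in(x,y)}c(\alpha_{vx},\alpha_{vy}).\]
Each turn contributes $\pm1$ to the sum, and the other points contribute $0$. The first term is $\pm1$ if the number of turns is even, and $0$ if it is odd. So $\tau(x,y)$ is an odd integer. Moreover, $\tau(y,x)=-\tau(x,y)$, and $\tau(x,y)=1$ if $[x,y]$ is ascending.

\begin{claim}
For distinct $x,y,z\in Y$ we have $\tau(x,y)+\tau(y,z)+\tau(z,x)=\pm1$.
\end{claim}
\begin{proof}[Proof of the claim]
Put $e(\alpha,\beta)=c(\alpha,\beta)+\frac12(s(\alpha)-s(\beta))$. Totally order the labelled directions at a point by listing those with $s=1$ first, and comparing directions of equal sign by their labels. Then $e(\alpha,\beta)=1$ if $\alpha$ precedes $\beta$, and $e(\alpha,\beta)=-1$ otherwise. For $v\in(x,y)$, the definition of $\tau$ gives
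\begin{equation}\label{eqn split}
\tau(x,y)=\tau(x,v)+\tau(v,y)+e(\alpha_{vx},\alpha_{vy}).
\end{equation}
This proves the claim when one of the three points lies between the other two. Otherwise $x,y,z$ lie in distinct directions $\alpha,\beta,\gamma$ at their median. Applying \eqref{eqn split} three times and using antisymmetry, the sum becomes
\[e(\alpha,\beta)+e(\beta,\gamma)+e(\gamma,\alpha).\]
The three terms are not all equal, since the directions are totally ordered.
\end{proof}

Declare $x<y$ when $\tau(x,y)>0$. For distinct $x,y\in Y$ exactly one of $x<y$ and $y<x$ holds, and the claim excludes $x<y<z<x$. Hence this is a total order. It depends measurably and equivariantly on the labels, so its law is invariant.
\end{proof}

\subsection{The tree of a foliation}

The following construction imitates the dual tree of a measured foliation. There need not be a transverse measure invariant under the deck group, but a quasi-invariant measure will do.

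\begin{prop}\label{prop dual tree}
Let $\calf$ be a co-oriented foliation of a closed connected manifold $M$, with no null-homotopic closed transversal, and let $G=\pi_1M$. Then $G$ acts on an oriented tree $T$, and there is a $G$-map $\rho\colon\widetilde M\to T$ that is constant on leaves and sends positive transversals to ascending arcs.
\end{prop}
\begin{proof}
The lifted foliation has no closed transversals, so Lemma~\ref{lem leaves} applies to it. Cover $M$ by finitely many charts, and let $U_1,U_2,\dots$ be their lifts. Identify the set of plaques of each $U_k$ with $(0,1)$, and let $\Theta$ be the disjoint union of these intervals. Let $\mu$ be the finite measure on $\Theta$ equal to $2^{-k}$ times Lebesgue measure on the $k$th interval. The group $G$ permutes the intervals and preserves the null sets of $\mu$. For $\theta\in\Theta$ let $\lambda_\theta$ be the leaf containing that plaque. By Lemma~\ref{lem leaves}\eqref{leaves 1}, a given point of $\widetilde M$ lies on $\lambda_\theta$ only for a countable, hence null, set of $\theta$.

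For $p\in\widetilde M$ put
\[A_p=\{\theta\in\Theta:p\in\lambda_\theta^+\}.\]
By Lemma~\ref{lem leaves}\eqref{leaves 3}, this set meets each interval in an initial segment, so it is measurable. Consider the measurable subsets of $\Theta$ modulo null sets, with the metric $d(A,A')=\mu(A\mathbin{\triangle}A')$ and the partial order given by inclusion. Since $\mu$ is finite and its translates are absolutely continuous with respect to it, $G$ acts on this space by order-preserving homeomorphisms. Let $\rho(p)$ be the class of $A_p$, and let $T=\rho(\widetilde M)$.

The map $\rho$ is equivariant and constant on leaves. If $p_j\to p$, then the indicator functions of $A_{p_j}$ converge to that of $A_p$ at every $\theta$ with $p\notin\lambda_\theta$. By dominated convergence $\rho$ is continuous, and so $T$ is connected.

\begin{claim}
The space $T$ is an $\RR$-tree.
\end{claim}
\begin{proof}[Proof of the claim]
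Take $p_1,\dots,p_4\in\widetilde M$ and write $d_{ij}=d(\rho(p_i),\rho(p_j))$. For almost every $\theta$, the two sides of $\lambda_\theta$ partition the four points. By Lemma~\ref{lem leaves}\eqref{leaves 3}, at most one of the three partitions into two pairs occurs. Let $a$ be the measure of the set of $\theta$ giving a partition into two pairs, and let $b$ be the measure of the set of $\theta$ separating one point from the other three. Then the sums
\[d_{12}+d_{34},\qquad d_{13}+d_{24},\qquad d_{14}+d_{23}\]
are $b$, $b+2a$, and $b+2a$ in some order. Thus $T$ is $0$-hyperbolic, and a connected $0$-hyperbolic metric space is an $\RR$-tree \cite[Lemma~2.4.13]{Chiswell}.
\end{proof}

Suppose that a positive transversal runs from $p$ to $q$. By Lemma~\ref{lem leaves}\eqref{leaves 2} we have $A_p\subseteq A_q$, and $A_q\smallsetminus A_p$ contains all plaques crossed by the interior of the transversal. These form a set of positive measure. So $\rho$ is strictly increasing along positive transversals, and maps them to ascending arcs.

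Finally, any two points of $\widetilde M$ are joined by a finite concatenation of transversals and paths in leaves. Hence every arc of $T$ is contained in a finite union of monotone arcs. It meets each of these in a closed subarc or not at all, and so it can be subdivided into finitely many monotone arcs.
\end{proof}

\section{The main results}\label{sec proofs}

\begin{prop}\label{prop complexes}
Let $C$ be a complex of free $\QQ G$-modules, finitely generated in degrees at most $n$, with $\Sig^n(C;\QQ)\neq\emptyset$. Then $b_i^{(2)}(C)=0$ for $i\leq n$, and $C$ is of determinant class up to degree $n$.
\end{prop}
\begin{proof}
The complex $D$ of Proposition~\ref{prop pushing} has both properties, by Proposition~\ref{prop criterion}. They pass to $C$ by homotopy invariance of homology and Lemma~\ref{lem homotopy}.
\end{proof}

\begin{restate}{Theorem~\ref{thm groups}}
Suppose that $G$ is a countable group of type $\FP_n(\QQ)$ with $\Sig^n(G;\QQ)\neq\emptyset$. Then $b_i^{(2)}(G)=0$ for all $i\leq n$, and $G$ is of determinant class up to degree $n$.
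\end{restate}
\begin{proof}
Let $P\in\Sig^n(G;\QQ)$. Choose a free resolution $C$ of $\QQ$ over $\QQ G$ and a projective resolution $F$ of $\QQ$ over $\QQ P$, both finitely generated in degrees at most $n$. The identity of $\QQ$ lifts to a $\QQ P$-chain map $F\to C$, whose restriction to degrees at most $n$ is an $n$-equivalence. So $P\in\Sig^n(C;\QQ)$, and Proposition~\ref{prop complexes} applies.
\end{proof}

Theorem~\ref{thm spaces} is the case $C=C_\bullet(\widetilde X;\QQ)$ of Proposition~\ref{prop complexes}.

\begin{remark}
The applications to manifolds in \cite{HK} extend accordingly. By Poincar\'e duality, a closed connected $2n$-manifold with non-zero Euler characteristic has a non-zero $\ell^2$-Betti number in some degree at most $n$, so its invariant $\Sig^n$ is empty. Likewise, a closed aspherical $m$-manifold satisfies the Singer Conjecture if its fundamental group has a cone of type $\FP_k(\QQ)$ with $k=\lceil m/2\rceil-1$.
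\end{remark}

A subset of a finitely generated group $G$ is \emph{coarsely connected} if there is a finite symmetric set $S\subseteq G$ such that any two of its points can be joined, within the subset, by steps $g\mapsto gs$ with $s\in S$.

\begin{restate}{Corollary~\ref{cor cones}}
If $G$ is finitely generated and $b_1^{(2)}(G)\neq0$, then no cone in $G$ is coarsely connected. In particular, no left order on $G$ has a finitely generated or regular positive cone.
\end{restate}
\begin{proof}
Suppose that a cone $P$ is coarsely connected, with $S$ as above. The augmentation ideal of $\QQ P$ is then spanned by the elements $gs-g$ with $s\in S$ and $g,gs\in P$. We have
\[gs-g=g(s-1)=-gs(s^{-1}-1),\]
and one of $s$ and $s^{-1}$ lies in $P$. So the finitely many elements $s-1$ with $s\in S\cap P$ generate the augmentation ideal as a left ideal. Thus $P$ is of type $\FP_1(\QQ)$, contradicting Theorem~\ref{thm groups}.

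Adding the identity to the positive cone of a left order gives a cone in our sense, and positive cones that are finitely generated or regular are coarsely connected \cite{AABR}.
\end{proof}

\begin{restate}{Theorem~\ref{thm foliations}}
Let $M$ be a closed connected smooth manifold with a codimension-one $C^1$ foliation. If no closed transversal is null-homotopic, then $b_i^{(2)}(\widetilde M;\pi_1M)=0$ for all $i$, and $\widetilde M$ is of determinant class.
\end{restate}
\begin{proof}
The hypothesis passes to a double cover and the conclusion descends from one, so we may assume that the foliation is co-oriented. Let $G=\pi_1M$, and take $\rho\colon\widetilde M\to T$ from Proposition~\ref{prop dual tree}. Write $p\ll q$ if $[\rho(p),\rho(q)]$ is an ascending arc. This relation is transitive and $G$-invariant. Lift to $\widetilde M$ a Riemannian metric on $M$ and a smooth vector field positively transverse to the foliation. Let $\psi_t$ be the resulting equivariant flow.

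\begin{claim}
There is $\varepsilon>0$ such that $p'\ll q'$ whenever some $p\in\widetilde M$ satisfies $d(p',p)<\varepsilon$ and $d(q',\psi_1(p))<\varepsilon$.
\end{claim}
\begin{proof}[Proof of the claim]
Fix $p$ and a small $\delta>0$. In a chart around $p$, all points $p'$ near $p$ lie on plaques below that of $\psi_\delta(p)$, so $p'\ll\psi_\delta(p)$. Similarly, $\psi_{1-\delta}(p)\ll q'$ for all $q'$ near $\psi_1(p)$. Since $\psi_\delta(p)\ll\psi_{1-\delta}(p)$, the relation $\ll$ contains a neighbourhood of the graph of $\psi_1$. The group $G$ acts cocompactly on this graph, which gives a uniform $\varepsilon$.
\end{proof}

Choose a triangulation $K$ of $M$ whose lifted simplices have diameter less than $\varepsilon$. Take a simplicial approximation, from a subdivision of $K$ to $K$, of the time-one map of the flow on $M$. It is joined to the identity by the flow followed by a linear homotopy within simplices. Lifting this homotopy gives an equivariant cellular map $\eta\colon\widetilde K\to\widetilde K$, equivariantly homotopic to the identity, such that $\eta(p)$ and $\psi_1(p)$ always lie in a common simplex. The induced map $f$ on $C_\bullet(\widetilde K;\QQ)$ is chain homotopic to the identity over $\QQ G$.

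Fix $i$, and let $B$ be the free $G$-set of $i$-simplices of $\widetilde K$, oriented equivariantly. Write $\hat\sigma$ for the barycentre of $\sigma\in B$. If $\sigma'$ lies in the support of $f(\sigma)$, then $\hat\sigma'=\eta(p)$ for some $p\in\sigma$, and the claim gives $\hat\sigma\ll\hat\sigma'$. Put $v(\sigma)=\rho(\hat\sigma)$. Proposition~\ref{prop tree order} with $Y=v(B)$, together with Remark~\ref{rem ties}, shows that $f$ is triangular in degree $i$. Proposition~\ref{prop criterion} completes the proof.
\end{proof}

Corollary~\ref{cor analytic} follows by combining this with Theorem~\ref{thm Haefliger}.

\section{Quasimorphisms}\label{sec quasi}

In this section we prove Theorem~\ref{thm quasi}. Recall that $q\colon G\to\RR$ is a \emph{quasimorphism} if $q(gh)-q(g)-q(h)$ is bounded. Every quasimorphism is at bounded distance from a unique \emph{homogeneous} one, meaning one that is a homomorphism on each cyclic subgroup.

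Our group is the graph product of five copies of $\ZZ/3$ over a pentagon,
\[G=\langle a_i\ (i\in\ZZ/5)\mid a_i^3,\ [a_i,a_{i+1}]\rangle.\]
It acts on a two-dimensional $\mathrm{CAT}(-1)$ building with a pentagon as strict fundamental domain, and the stabilisers of faces, edges, and vertices have orders $1$, $3$, and $9$ \cite{Bourdon}. So $G$ is hyperbolic, and the $\ell^2$-Euler--Poincar\'e formula \cite[Theorem~6.80]{Lueck2002} gives
\begin{equation}\label{eqn Euler}
b_2^{(2)}(G)-b_1^{(2)}(G)=1-\frac53+\frac59=-\frac19.
\end{equation}

A word in the letters $a_i^{\pm1}$ is \emph{reduced} if any two letters with the same index $i$ are separated by a letter with index outside $\{i-1,i,i+1\}$. Shortest words are reduced, and two reduced words for the same element differ by swaps of adjacent commuting letters \cite{Green}. Let $q_i(g)\in\ZZ$ be the exponent sum of $a_i$ in a reduced word for $g$, and put $q=\sum_iq_i$.

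\begin{lemma}\label{lem quasi}
Each $q_i$ is a quasimorphism, and $q_i(ga_j)=q_i(g)$ for $j\neq i$.
\end{lemma}
\begin{proof}
Write $G=A*_L(L\times\langle a_i\rangle)$, where $A=\langle a_j:j\neq i\rangle$ and $L=\langle a_{i-1},a_{i+1}\rangle$. Let $o$ be the vertex of the Bass--Serre tree with stabiliser $A$. The vertices outside $Go$ are trivalent, and rotation by $a_i$ determines a $G$-invariant cyclic order on the edges at each of them. For $x,y\in Go$, define $r(x,y)$ by summing over the trivalent vertices of $[x,y]$, counting $1$ if the geodesic leaves by the successor of the edge by which it entered, and $-1$ otherwise.

The function $r$ is invariant and antisymmetric. In $r(x,y)+r(y,z)+r(z,x)$ all contributions cancel except those at the median, so this sum has absolute value at most $3$. A reduced word for $g$ traces a path from $o$ to $go$ without backtracking, and hence $q_i(g)=r(o,go)$. Both assertions follow.
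\end{proof}

The next argument is Morse theory in the style of Bestvina--Brady \cite{BB}. We work in the Cayley graph for the generators $a_i^{\pm1}$, with $q$ as height.

\begin{lemma}\label{lem connected}
Every vertex has a higher neighbour, and $\{g:q(g)\geq0\}$ spans a connected subgraph.
\end{lemma}
\begin{proof}
If no reduced word for $g$ ends in a letter of index $i$, then $q(ga_i^{\pm1})=q(g)\pm1$. Applying this to a shortest element of each coset of $\langle a_i\rangle$, we see that adjacent vertices have different heights.

Let $I(g)$ be the set of indices $i$ for which $g\langle a_i\rangle$ contains a vertex higher than $g$. If $i\notin I(g)$, then some reduced word for $g$ ends in a letter of index $i$. Two distinct such indices must be adjacent in the pentagon. Hence $I(g)$ spans a non-empty connected subgraph of the pentagon.

Two higher neighbours of $g$ in the same coset $g\langle a_i\rangle$ are adjacent. If $ga_i^k$ and $ga_{i+1}^l$ are both higher than $g$, then so is their common neighbour $ga_i^ka_{i+1}^l$, because Lemma~\ref{lem quasi} gives
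\[q(ga_i^ka_{i+1}^l)-q(g)=\big(q(ga_i^k)-q(g)\big)+\big(q(ga_{i+1}^l)-q(g)\big).\]
Since $I(g)$ is connected, any two higher neighbours of $g$ are therefore joined by a path lying strictly above $g$.

Now join two vertices of non-negative height by a path, and suppose that its minimal height is negative. At each vertex of minimal height, both neighbours along the path are higher, so we can bypass that vertex. This raises the minimum, and after finitely many repetitions the minimum is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm quasi}]
By \eqref{eqn Euler} we have $b_1^{(2)}(G)\geq1/9$. Let $\varphi$ be the homogenisation of $q$. As every vertex has a higher neighbour, $q$ is unbounded, so $\varphi\neq0$. For the same reason, any two of the sets $\{q\geq t\}$ with $t\in\RR$ are at finite Hausdorff distance. The set $\{\varphi\geq0\}$ lies between two of them, so it is coarsely connected by Lemma~\ref{lem connected}. The automorphism of $G$ that inverts every $a_i$ takes $\varphi$ to $-\varphi$, so $\{\varphi\leq0\}$ is coarsely connected as well.
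\end{proof}

\section{Some examples}\label{sec ex}

Our first example shows that $\Sig^n$ can be non-empty when the classical invariants of all finite-index subgroups are empty.

\begin{example}[Lifts of circle actions]\label{ex lifts}
Let $\Gamma$ be a group of type $\FP_n(\QQ)$ acting faithfully on $\RR/\ZZ$ by orientation-preserving homeomorphisms. Let $G$ be the group of all lifts of its elements to $\RR$, let $z\in G$ be the unit translation, and put $P=\{g:g(0)\geq0\}$. The lifts in $P$ of a given element of $\Gamma$ form a ray $\{z^kg:k\geq0\}$, so the sequence
\[0\to\QQ P\xrightarrow{1-z}\QQ P\to\QQ\Gamma\to0\]
is exact. Finitely generated free $\QQ\Gamma$-modules thus have finite free resolutions over $\QQ P$, and it follows that $P\in\Sig^n(G;\QQ)$.

Take $\Gamma$ to be Thompson's circle group. It is infinite, simple, and of type $\FP_\infty$, and its lift $G$ is perfect; see \cite{GS}. A finite-index subgroup of $G$ maps onto $\Gamma$, so it contains $[G,G]=G$. Hence no finite-index subgroup of $G$ has a non-zero character, whereas $\Sig^n(G;\QQ)\neq\emptyset$ for every $n$.
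\end{example}

\begin{example}[Groups of deficiency at least two]
A group with a finite presentation on $k$ generators and $l$ relators has $b_1^{(2)}\geq k-l-1$, so Corollary~\ref{cor cones} applies whenever $k-l\geq2$. This includes every one-relator group on at least three generators. The corollary also applies to free products of two infinite finitely generated groups, and to non-abelian limit groups by \cite{Pichot}, recovering those cases of \cite{HS,AABR}.
\end{example}

\begin{example}[Manifolds without analytic foliations]
Let $N$ be a closed connected smooth manifold with $\chi(N)\neq0$ and infinite fundamental group, for instance a product of hyperbolic surfaces, and let $M=N\times S^3$. The Reeb foliation of $S^3$ pulls back to a smooth foliation of $M$, and Haefliger's obstruction vanishes since $\pi_1M$ is infinite. By the K\"unneth formula, however, $\widetilde M$ has a non-zero $\ell^2$-Betti number. So every codimension-one $C^1$ foliation of $M$ has a null-homotopic closed transversal, and none is real analytic. The same conclusion holds for every closed manifold whose fundamental group has non-zero first $\ell^2$-Betti number.
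\end{example}

\end{document}
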